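\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\HH{\mathcal H}
\newcommand\NN{\mathcal N}
\newcommand\LL{\mathcal L}
\newcommand\RR{\mathcal R}
\newcommand\TT{\mathcal T}
\newcommand\id{\mathrm{id}}
\newcommand\br[1]{[\![#1]\!]}
\newcommand\spl[2]{\langle #1,#2\rangle}
\newcommand\lft{\mathsf l}
\newcommand\rgt{\mathsf r}
\DeclareMathOperator{\Ind}{Ind}

\title{The Khovanov Homology of the Powers of a Braid Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every positive function that is computable in linear space is the sequence of leading coefficients of the Khovanov polynomials of the closures of $\alpha\beta^n$, for suitable positive braids $\alpha$ and $\beta$. These polynomials therefore need not satisfy any recurrence, and their leading coefficients can grow at an uncomputable rate. For one fixed $\beta$, no algorithm decides from $\alpha$ whether all the leading coefficients equal $1$.
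\end{abstract}

\maketitle

\section{Introduction}

Spanning tree models raise the hope that Khovanov homology is not much less tractable than the count of spanning trees. Wehrli \cite{wehrli} and Champanerkar and Kofman \cite{ck} reduced the bigraded complex to one indexed by spanning trees, though without a formula for its differential. Roberts \cite{roberts} wrote down a spanning tree differential in closed form, and Jaeger \cite{jaeger} proved that for knots it computes reduced homology over $\F_2$ with the two gradings merged.

Periodic diagrams are a natural test of this hope. Let $K_n$ be the closure of the braid $\alpha\beta^n$. The number of spanning trees and the Jones and HOMFLYPT polynomials of $K_n$ are computed by powers of a transfer matrix (compare \cite{ms}), so they satisfy linear recurrences in $n$. Such recurrences have been sought for Khovanov polynomials under the name of evolution \cite{am}. In the same spirit, Przytycki and Silvero \cite{ps} conjectured that the Khovanov homology of a closed braid on a fixed number of strands can be computed in polynomial time. Kelom\"aki and Sch\"utz \cite{ks} proved this for three strands.

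We show that no transfer matrix exists, and that the homology of $K_n$ can depend on $n$ in an almost arbitrary way. Given any positive function $f$ that is computable in space $O(n)$, we construct positive braids $\alpha$ and $\beta$ such that every $K_n$ is a knot and the leading coefficient of its Khovanov polynomial, over any field, is $f(n)$ (Theorem~\ref{main}). The construction has the following consequences.
\begin{itemize}
\item The Khovanov polynomials of $K_n$ may satisfy no linear recurrence, even with coefficients that are polynomial in $n$, $t^n$ and $q^n$. The growth rate of their leading coefficients may be an uncomputable number (Corollary~\ref{wild}).
\item For one fixed $\beta$ it is undecidable, given $\alpha$, whether the leading coefficient is $1$ for all $n$ (Theorem~\ref{undecidable}).
\item The integral homology of $K_n$ may have $p$-torsion for every prime $p<2^n$ (Theorem~\ref{torsion}). So the integral form of the conjecture of Przytycki and Silvero fails without any complexity hypothesis, because the list of cyclic summands is too long to write down.
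\end{itemize}
We know of no earlier undecidability result for Khovanov homology.

The proof builds on several known ideas. Gonz\'alez-Meneses, Manch\'on and Silvero \cite{gms} identified the extreme Khovanov homology of a diagram with the homology of the independence complex of a bipartite circle graph. We pass to arbitrary graphs by using twisted four-strand cables, whose limiting behavior was found by Rozansky \cite{rozansky}; see also Willis \cite{willis}. What we need beyond this is a local estimate, which shows that a fixed amount of twisting suffices however long the braid is. The independence complexes are then made to compute the graded pieces of a quadratic algebra. That Hilbert series of finitely presented algebras can be irrational, and are subject to undecidability, is due to Shearer \cite{shearer} and Anick \cite{anick}. Related encodings of computation in graphs appear in \cite{wrochna} and \cite{crichigno}.

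Our method controls only the top quantum degree. We do not know whether the singly graded homology computed by Roberts' complex is equally wild. The number of strands is large, and we have not tried to minimize it.

\section{Definitions}

We write $Kh^{i,j}(K)$ for integral Khovanov homology \cite{khovanov}. The \emph{Khovanov polynomial} over a field $\F$ is $P_K=\sum\dim Kh^{i,j}(K;\F)\,t^iq^j$. Its monomials are ordered first by the exponent of $q$ and then by that of $t$.

\begin{definition}
A knot $K$ has \emph{corner} $M$ at $(i,j)$ if $Kh^{i,j}(K)\cong M$, and $Kh^{i',j'}(K)=0$ whenever $j'>j$, or $j'=j$ and $i'>i$.
\end{definition}

If $M\otimes\F\ne0$, the universal coefficient theorem shows that the leading term of $P_K$ is $\dim(M\otimes\F)\,t^iq^j$.

For tangles we use Bar-Natan's category of dotted cobordisms over $\Z$ \cite{bn,bnfast}. A saddle has $q$-degree $-1$, a dot has $q$-degree $-2$, and $\{a\}$ denotes a shift in $q$-degree. A circle is isomorphic to $\emptyset\{1\}\oplus\emptyset\{-1\}$. We may therefore write every complex as a sum of \emph{terms} $x\{a\}$, where the diagram $x$ has neither crossings nor circles. A non-zero component of the differential from $x\{a\}$ to $y\{b\}$ forces $a\le b$. If $a=b$, it is a multiple of an identity map.

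The complex $\br T$ of an unoriented tangle diagram is built from the complexes
\[
(\text{$0$-smoothing})\{-1\}\longrightarrow(\text{$1$-smoothing})
\]
of its crossings, placed in homological degrees $-1$ and $0$. The $0$-smoothing of the braid generator $\sigma_i$ is the identity, and its $1$-smoothing is the cup-cap diagram $E_i$. If $T$ is oriented and has $n_\pm$ crossings of each sign, then
\begin{equation}\label{shift}
\br T\ \text{ shifted by the bidegree }\ (n_+,\,2n_+-n_-)
\end{equation}
is an isotopy invariant up to homotopy, and for a link it computes $Kh$. In particular, if $T'$ results from $T$ by a second Reidemeister move that removes two crossings, then $\br T$ is homotopy equivalent to $\br{T'}$ shifted by $(-1,-1)$.

We use three standard facts.
\begin{itemize}
\item If we smooth some crossings of $T$ in all possible ways and simplify the complex of each resulting diagram, then $\br T$ is homotopy equivalent to a complex made up of the terms of the simplified complexes.
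\item Two terms joined by an isomorphism can be cancelled \cite{bnfast}.
\item Isotopic link cobordisms induce the same map on homology up to sign \cite{jacobsson,bn}.
\end{itemize}

For a twist region on two strands, the usual computation gives
\begin{equation}\label{twist}
\br{\sigma^r}\{1-r\}\simeq\bigl(\id\{1-2r\}\to E\{2-2r\}\to\dots\to E\{-2\}\to E\bigr),
\end{equation}
with the last term in homological degree $0$. Modulo $2$, the copies of $E$ form one of the twisted complexes of \cite{jaeger}: each arc of $E$ carries a marking, whose weight is the operator that moves one step along the sequence.

The \emph{independence complex} $\Ind(G)$ of a graph $G$ has as simplices the sets of pairwise non-adjacent vertices. In reduced homology the empty set counts as a simplex of dimension $-1$.

Finally, let $V$ be a free abelian group of finite rank. For subgroups $R_1,\dots,R_{N-1}$ of $V\otimes V$, put
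\[
M(R_1,\dots,R_{N-1})=V^{\otimes N}\Big/\sum_k V^{\otimes(k-1)}\otimes R_k\otimes V^{\otimes(N-k-1)}.
\]
When all $R_k$ are equal, this is the degree $N$ part of a quadratic algebra.

\section{Properties of twisted cables}

In this section we find the highest terms in the complex of a torus braid on four strands. Let $a_0=\{14,23\}$ and $a_1=\{12,34\}$ be the crossingless matchings of four points. A diagram with four upper and four lower endpoints is \emph{split} if no arc runs from top to bottom. We write $\spl ij$ for the split diagram with $a_i$ at the top and $a_j$ at the bottom. Put $\rho=\sigma_1\sigma_2\sigma_3$.

\begin{proposition}\label{box}
Let $m\ge1$, and let $B$ be $\br{\rho^{4m+1}}$ shifted by $(4m+1,0)$. Then $B$ is homotopy equivalent to a bounded complex with the following terms:
\begin{enumerate}
\item[(a)] one copy each of $\spl01\{-2\}$ and $\spl10\{-2\}$, in homological degree $0$;
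\item[(b)] one copy each of $\spl00\{-3\}$ and $\spl11\{-3\}$, in homological degree $-1$;
\item[(c)] split diagrams with shift at most $-4$;
\item[(d)] non-split diagrams with shift at most $-4m$.
\end{enumerate}
The components of the differential from $\spl11\{-3\}$ to the two terms in \textup{(a)} are saddles, up to sign.
\end{proposition}

\begin{proof}
We begin with the non-split terms. The full twist $\rho^4$ equals $J_2J_3J_4$, where $J_k=\sigma_{k-1}\cdots\sigma_1\sigma_1\cdots\sigma_{k-1}$. The all-$1$ smoothing of $J_k$ has one circle. Each change to a $0$-smoothing lowers the shift by one and adds at most one circle. Hence every smoothing of $J_k$ contributes shifts of at most $1$. The all-$0$ smoothing is the identity with shift $-2(k-1)$, and every other smoothing has a turnback. We distinguish three cases.
\begin{itemize}
\item $J_2$ is smoothed with a turnback. Four Reidemeister moves pull the turnback through $J_3J_4$ and leave a two-crossing clasp. Only the all-$0$ smoothing of the clasp is non-split, so non-split terms have shift at most $1-4-2$.
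\item $J_2$ is smoothed to the identity and $J_3$ has a turnback. Two Reidemeister moves reduce $J_4$ to a clasp, and non-split terms have shift at most $-2+1-2-2$.
\item Both are smoothed to the identity. Then all terms have shift at most $-2-4+1$.
\end{itemize}
So $\br{\rho^4}$ is homotopy equivalent to a complex whose non-split terms have shift at most $-5$. A composite of two terms is non-split only if both are, and it then contains at most one circle. The terms of $\br\rho$ have non-positive shift. Composing $m$ full twists with $\rho$, we may assume that all non-split terms of $B$ have shift at most $-5m+m$. This is (d).

Next, close off either end of $\rho^{4m+1}$ with $a_j$ and orient the result. In each copy of $\rho$ one strand crosses the other three, exactly one of which is parallel to it. Hence $n_+=4m+1$ and $n_-=8m+2$. Up to isotopy, $\rho$ rotates a matching by one step, which exchanges $a_0$ and $a_1$. By \eqref{shift}, the composite of $B$ with $a_j$ on either side is homotopy equivalent to $a_{1-j}$, without any shift.

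We express this in terms of Khovanov's arc algebra \cite{functor}. For a diagram $x$, let $e_i\Phi(x)e_j$ be the Khovanov group of $x$ closed off by $a_i$ above and $a_j$ below, shifted by $\{-2\}$. Let $\Phi(x)$ be the sum of these four groups. The arc algebra $\HH=\Phi(\id)$ lies in $q$-degrees $\le0$. Its degree $0$ part has basis $e_0,e_1$, and its degree $-1$ part has as basis the two saddles, which lie in $e_0\HH e_1$ and $e_1\HH e_0$. Each $\Phi(x)$ is a bimodule over $\HH$, and
\[
\Phi(\spl ij\{-2\})=\HH e_i\otimes e_j\HH .
\]
By the previous paragraph, the homology $\NN$ of $\Phi(B)$ lies in homological degree $0$, and
\begin{equation}\label{free}
\NN e_j\cong\HH e_{1-j}\ \text{ as left modules},\qquad
e_i\NN\cong e_{1-i}\HH\ \text{ as right modules}.
\end{equation}
A closed-off non-split diagram has at most three circles. So the terms in (d) contribute to $\Phi(B)$ only in $q$-degrees $\le-3$, and we can ignore them below.

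The terms of $B$ equal to $\spl ij\{a\}$, with the components of the differential between them, form a complex $U_{ij}^a$ of free abelian groups. If its homology is free, cancellation replaces it by its homology. We work downward from the largest shift $a$ that occurs.

The part of $\Phi(B)$ in $q$-degree $a+2$ is then $\bigoplus U^a_{ij}$. If $a>-2$, it is acyclic by \eqref{free}, and we cancel it. For $a=-2$, formula \eqref{free} shows that $U_{ij}^{-2}$ has homology $\Z$ in degree $0$ if $i\ne j$, and is acyclic if $i=j$. This leaves the terms in (a).

Now consider $e_i\Phi(B)e_j$ in $q$-degree $-1$. If $i\ne j$, it equals $U_{ij}^{-3}$, which is thus acyclic. If $i=j$, it consists of $U_{ii}^{-3}$ and a subcomplex $\Z^2$ in homological degree $0$. This $\Z^2$ has basis $s\otimes e_i$ and $e_i\otimes s'$, where $s$ and $s'$ are the saddles, with one element coming from each term in (a). By \eqref{free} the homology is $\Z$. The first basis element generates it by the statement about left modules, and the second by the statement about right modules. Hence $U_{ii}^{-3}$ has homology $\Z$ in degree $-1$, and a generator maps to $(\pm1,\pm1)\in\Z^2$. This gives (b) and the claim about the differential. The remaining split terms are as in (c).
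\end{proof}

\section{Independence complexes}

In this section we translate graphs into braids, one vertex at a time. A graph on the vertices $1,\dots,N$ has \emph{bandwidth} at most $b$ if $|u-v|\le b$ for every edge $\{u,v\}$. Its \emph{pattern} at $k$ is the set of pairs $(u-k,v-k)$ for which $\{u,v\}$ is an edge and $u\le k\le v$. For fixed $b$ there are finitely many patterns.

\begin{theorem}\label{graphs}
Given $b$, one can compute a number of strands $W$, a positive braid $\gamma_0$ with a pair of integers $(i_0,j_0)$, and for each pattern a positive pure braid with a pair of integers, so that the following holds.

Let $G$ have bandwidth at most $b$, and let $\gamma_k$ and $(i_k,j_k)$ belong to its pattern at $k$. Put $i=\sum_{k=0}^Ni_k$ and $j=\sum_{k=0}^Nj_k$. Then the closure $K$ of $\gamma_0\gamma_1\cdots\gamma_N$ is a knot, its Khovanov homology vanishes in $q$-degrees above $j$, and
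\[
Kh^{i-r,j}(K)\cong\widetilde H_{r-1}(\Ind(G))\qquad\text{for all }r.
\]
\end{theorem}

\begin{corollary}\label{algebras}
Let $\RR$ be a finite set of subgroups of $V\otimes V$, and let $R\in\RR$. There is a positive braid $\beta$ with the following property. From any two finite sequences $\mathbf R'$ and $\mathbf R''$ in $\RR$, one can compute a positive braid $\alpha$ such that for all $n\ge0$ the closure of $\alpha\beta^n$ is a knot with corner
\[
M(\mathbf R',\underbrace{R,\dots,R}_{n+2},\mathbf R'').
\]
The bidegree of the corner is an affine function of $n$.
\end{corollary}

\begin{proof}
We first realize $M(R_1,\dots,R_{N-1})$ as the lowest homology of an independence complex. Let $X_1,\dots,X_N$ be discrete sets of size $\operatorname{rank}V+1$, and identify $\widetilde H_0(X_k)$ with $V$. The join $A_k=X_k*X_{k+1}$ is a connected graph with $H_1(A_k)=V\otimes V$. Attach discs to it along loops that represent generators of $R_k$, and triangulate without subdividing $A_k$. Then subdivide barycentrically all simplices that are not in $A_k$, and call the result $Z_k$. We make these choices once for each member of $\RR$.

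A simplex of $Z_k$ consists of a simplex $\sigma$ of $A_k$, possibly empty, and the barycenters of a chain of simplices outside $A_k$ that contain $\sigma$. Hence $Z_k$ is a flag complex and $A_k$ is a full subcomplex. Moreover $H_*(Z_k,A_k)$ is free and lies in degree $2$, and its boundary is $R_k$.

Let $Y_k$ be the set of vertices of $Z_k$ that are not in $A_k$. Define a graph $G$ on the vertices $X_1,Y_1,X_2,\dots,Y_{N-1},X_N$, in this order. Two vertices are adjacent if they lie in a common $Z_k$ but do not span an edge of it, or if one lies in $Y_k$ and the other in $Y_{k+1}$. The bandwidth of $G$ is bounded in terms of $V$ and $\RR$.

For an independent set, let $J$ be the set of indices $k$ for which it meets $Y_k$. No two elements of $J$ are consecutive. Filter the augmented chain complex of $\Ind(G)$ by $|J|$. The graded piece belonging to $J$ is the tensor product of the relative complexes $C_*(Z_k,A_k)$ for $k\in J$ and the augmented complexes of the remaining $X_l$. Its homology lies in dimension $N-1+|J|$. So $\widetilde H_r(\Ind(G))=0$ for $r<N-1$, and $\widetilde H_{N-1}(\Ind(G))$ is the cokernel of the map from the pieces with $|J|=1$ to $V^{\otimes N}$. This cokernel is $M(R_1,\dots,R_{N-1})$, which by Theorem~\ref{graphs} is the corner of the knot associated to $G$.

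The patterns at the vertices of $X_k\cup Y_k$ depend only on $R_{k-1}$, $R_k$ and $R_{k+1}$. So $n+2$ consecutive copies of $R$ produce $n$ consecutive copies of one braid $\beta$. After a cyclic rotation, the rest of the word is a braid $\alpha$ that does not depend on $n$. Each copy of $\beta$ adds the same amount to the bidegree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{graphs}]
We construct a link diagram, turn it into a closed braid, and then compute.

\emph{The diagram.}
For a vertex of degree $d$, draw $d$ groups of four points on a horizontal line, and below the line a closed band that runs through all the groups. Precisely, two parallel arcs join the points $3$ and $4$ of each group to the points $2$ and $1$ of the next group, where the first group follows the last. Insert one crossing $\sigma$ between the two arcs that return to the first group. If $d=0$, take a closed band with this one crossing. We call it the \emph{vertex crossing}.

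The $0$-smoothing of the vertex crossing leaves the band whole, and the $1$-smoothing cuts it. Likewise, closing a group with $a_0$ lets the band pass, and closing it with $a_1$ cuts the band. A band that is cut $c\ge1$ times has $c$ boundary circles, and an uncut band has two.

For each edge of $G$, join a group at one of its ends to a group at the other by a \emph{cable} of four parallel strands. Each group is used once. Insert the braid $\rho^{4m+1}$ into each cable and call it a \emph{large box}. The number $m$ is chosen below.

We draw this diagram $D$ from bottom to top, with one slab for each vertex. Between slabs $k$ and $k+1$ there is one cable for each edge $\{u,v\}$ with $u\le k<v$, in lexicographic order. In slab $k$ we create the band of $k$ to the right of these cables. We then permute cables by positive crossings, close off the edges that end at $k$ with a large box and four nested caps each, and put the remaining cables in order. The slab depends only on the pattern at $k$. The width of $D$ is bounded in terms of $b$. So is the number of times that any one cable crosses a cable, which we bound by $\chi_0$. Let $\chi$ be the total number of cable crossings, each of which consists of $16$ crossings. We set
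\[
m=12\chi_0+2 .
\]

\emph{The braid.}
Let $W$ be even and exceed the maximal width by at least two. Pad each level of $D$ on the right with idle strands, up to a total of $W$. Whenever $D$ has a cup, we cap off the two rightmost idle strands. Whenever it has a cap, we create two idle strands at the far right. Each of these steps is a product of diagrams $E_i$, so each slab becomes a word in the $\sigma_i$ and $E_i$. To each slab append
\[
\omega=(E_{W-1}E_{W-2}\cdots E_1E_2\cdots E_{W-1})^W.
\]
Up to planar isotopy, $\omega$ is $E_{W-1}$ together with some circles, so it affects only idle strands. Add the word $E_1E_3\cdots E_{W-1}\,\omega$ as slab $0$. The closure of the entire word is $D$ together with $c_0$ disjoint circles.

Now replace each $E_i$ by $\sigma_i^{2m}$ or $\sigma_i^{2m+1}$, and call this twist region a \emph{small box}. Every permutation is represented by a subword of $\omega$, read as a word in adjacent transpositions. We can therefore choose the exponents so that slab $0$ becomes a braid $\gamma_0$ whose permutation is a $W$-cycle, and every other slab becomes a pure braid $\gamma_k$. These braids are positive, and the closure $K$ of their product is a knot.

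\emph{States.}
Replace each large box by the complex of Proposition~\ref{box}, and each small box by \eqref{twist}. The resulting complex $C$ computes $Kh(K)$, up to a shift that is a sum of contributions from the slabs.

A \emph{state} $s$ is a choice of a term in each box and of a smoothing of each vertex crossing. It determines a diagram $D_s$, in which only the cable crossings remain, and a total shift $a(s)$ in $q$-degree. The complex $C$ is the total complex of a double complex whose columns are sums of the complexes $\br{D_s}\{a(s)\}$. Let $h(s)$ be the highest $q$-degree in which $\br{D_s}\{a(s)\}$ has homology. A \emph{defect} of $s$ is a large box with a non-split term, or a small box with the term $\id$.

Suppose that $s$ has no defect. Then every cable has been cut into two halves, each capped off at its free end. Retracting the halves removes each cable crossing by eight Reidemeister moves. So $D_s$ is an unlink, say with $\ell(s)$ components, and $\br{D_s}$ is homotopy equivalent to the group of $\ell(s)$ circles shifted by $(-8\chi,-8\chi)$. Thus
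\begin{equation}\label{height}
h(s)=\ell(s)+a(s)-8\chi,
\end{equation}
and the homology in this $q$-degree is $\Z$.

Let $S$ be the set of vertices whose crossing has the $0$-smoothing, and let $c_v$ be the number of groups at $v$ that are closed by $a_1$. The band of $v$, with the shift of its crossing, contributes $1+c_v$ to \eqref{height} if $v\notin S$ or $c_v=0$. Otherwise it contributes $c_v-1$. We charge the summands $c_v$ to the edges. An edge with the term $\spl kl\{a\}$ then contributes $a+k+l$. By Proposition~\ref{box} this is at most $-1$, with equality exactly for
\begin{equation}\label{three}
\spl01\{-2\},\qquad\spl10\{-2\},\qquad\spl11\{-3\}.
\end{equation}
Therefore
\[
h(s)\le j_*:=N-|E(G)|+c_0-8\chi .
\]
Equality holds if and only if every small box has the unshifted term $E$, every edge has one of the terms \eqref{three}, and $c_v=0$ for all $v\in S$. We call these states \emph{admissible}.

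\emph{Defects.}
We claim that $h(s)<j_*$ if $s$ has $k\ge1$ defects. Let $s'$ be the state in which each defect is replaced by $\spl01\{-2\}$ or by $E$. Then
\[
a(s)\le a(s')-k(4m-2).
\]
Call a cable \emph{damaged} if one of its strands passes through a defect. There are at most $2k$ damaged cables. The halves of all other cables can still be retracted. This leaves a diagram $D^\circ$ with $\chi'\le2k\chi_0$ cable crossings, and $\br{D_s}$ is homotopy equivalent to $\br{D^\circ}$ shifted by $-8(\chi-\chi')$ in both degrees.

The $q$-degrees in $\br{D^\circ}$ are at most the number of circles in the all-$1$ smoothing of $D^\circ$. Smoothing a crossing changes the number of components by at most one. Changing the term in a box changes it by at most three, since any two crossingless matchings of eight points differ by at most three saddles. So there are at most $\ell(s')+3k+16\chi'$ circles, and
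\begin{align*}
h(s)&\le\ell(s')+3k+16\chi'-8(\chi-\chi')+a(s')-k(4m-2)\\
&\le h(s')+k(48\chi_0+5-4m)<j_* .
\end{align*}
This proves the claim. Note that $m$ does not depend on $N$.

\emph{The top degree.}
Take homology of the columns first. Nothing survives in $q$-degrees above $j_*$. In $q$-degree $j_*$ we get one copy of $\Z$ for each admissible state, and all of these lie in the row of degree $-8\chi$. The homology of $C$ in $q$-degree $j_*$ is therefore the homology of this row.

In an admissible state no edge has both ends in $S$, so $S$ is independent. An edge that meets $S$ has a forced term from Proposition~\ref{box}(a), and every other edge may have any of the terms \eqref{three}. Up to a constant, the homological degree is minus the sum of $|S|$ and the number of terms $\spl11$. The differential either removes a vertex from $S$, or replaces $\spl11$ by $\spl01$ or $\spl10$. Each of these components is a saddle that merges two circles of one band. After the cables are retracted, it is isotopic to the standard merge, which sends the top generator to the top generator. So each component is $\pm1$.

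Fix $S$. For an edge that does not meet $S$, the differential maps the states in which it has $\spl11$ isomorphically onto those in which it has $\spl01$, and likewise onto those in which it has $\spl10$. Cancelling in this way for each such edge, we find that the homology for fixed $S$ is $\Z$. It is generated by any one of the states without a term $\spl11$.

We are left with a complex that has one generator in degree $-|S|$ for each independent set $S$, and whose differential removes a vertex with coefficient $\pm1$. This is the augmented chain complex of $\Ind(G)$. Indeed, suppose that the signs have been made standard on all proper faces of $S$. Then the boundary of $S$ is a cycle with coefficients $\pm1$ on a sphere, so it is standard after a possible change of the sign of $S$.

Finally, $j_*$, $\chi$ and all the normalizing shifts are sums of contributions from the slabs. This defines the pairs $(i_k,j_k)$.
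\end{proof}

\section{Relation to Turing machines}

In this section we choose the relations in Corollary~\ref{algebras} so that the corner carries out a computation. Throughout, $K_n$ is the closure of $\alpha\beta^n$, and Khovanov polynomials are taken over an arbitrary field.

\begin{theorem}\label{main}
Let $f$ be a function on the non-negative integers such that the binary expansion of $f(n)$ can be written down in space $O(n)$. There are positive braids $\alpha$ and $\beta$ such that every $K_n$ is a knot with corner $\Z^{f(n)}$, at a bidegree that is an affine function of $n$. In particular, if $f(n)>0$ then the leading coefficient of $P_{K_n}$ is $f(n)$.
\end{theorem}

\begin{corollary}\label{wild}
\leavevmode
\begin{enumerate}
\item There are positive braids $\alpha$ and $\beta$ for which no relation
\[
a_0P_{K_n}+a_1P_{K_{n+1}}+\dots+a_dP_{K_{n+d}}=0
\]
holds for all large $n$, where the $a_k$ are polynomials in $n$, $t$, $q$, $t^n$ and $q^n$ that are not all zero.
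\item There are positive braids $\alpha$ and $\beta$ for which the $n$th root of the leading coefficient of $P_{K_n}$ converges to an uncomputable number.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $f(n)$ be $2$ if $n$ is a square and $1$ otherwise, and suppose that there is such a relation. Divide each $P_{K_n}$ by its leading monomial. Since the bidegree of the corner is affine in $n$, we obtain a relation of the same form with Laurent coefficients. For large $n$, the order of the monomials in $t$, $q$, $t^n$, $q^n$ that occur in these coefficients does not depend on $n$. Comparing coefficients of the largest one gives
\[
\sum_kb_k(n)f(n+k)=0
\]
for polynomials $b_k$ that are not all zero. Infinitely many of the intervals $[n,n+d]$ contain no square, so $\sum_kb_k=0$. If $n+k$ is a large square, it is the only square in the interval, so $b_k(n)=0$. Hence every $b_k$ vanishes, which is a contradiction.

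(2) Fix a machine that enumerates an undecidable set $I$ of positive integers. Let $\lambda_n$ be the sum of $2^{-e}$ over those $e\le n$ that it lists in its first $n$ steps. The function $f(n)=2^{\lfloor n\lambda_n\rfloor}$ is computable in space $O(n)$. Its $n$th root tends to $2^\lambda$, where $\lambda=\sum_{e\in I}2^{-e}$ is not computable.
\end{proof}

The theorem rests on the following lemma.

\begin{lemma}\label{machine}
Let $\LL$ be a language that can be decided in linear space. There are a group $V$, with a basis of letters that each carry an input symbol, and subgroups $R',R,R''\subset V\otimes V$ with the following property. For $N\ge3$, the quotient $M(R',R,\dots,R,R'')$ of $V^{\otimes N}$ is free, with one generator for each word of length $N$ in $\LL$. If we also set to zero all letters with a given input symbol in a given position, we delete exactly the generators of the words that have this symbol there.
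\end{lemma}

\begin{proof}
Let $\TT$ be a deterministic Turing machine that decides $\LL$ without leaving the $N$ cells of its input. Writing the state on the scanned cell, we regard its configurations as words of length $N$ over an alphabet $\Gamma$. Then $\TT$ halts in fewer than $|\Gamma|^N$ steps.

We build a second deterministic machine, whose head shuttles from the first cell to the last and back. Each cell holds an input symbol that never changes, a letter of $\Gamma$, and a digit in base $|\Gamma|$. The machine clears its finite control at the start of each round trip, and during the trip it does the following.
\begin{itemize}
\item It advances $\TT$ by at least one step, unless $\TT$ has halted. Moves to the right are made on the way out, and moves to the left on the way back.
\item On the way out, it adds one to the counter formed by the digits.
\item If the counter overflows and the accepting state of $\TT$ was seen on the way out, it spends the way back restoring the initial configuration of $\TT$ from the input symbols. If the counter overflows and that state was not seen, it stops.
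\end{itemize}
In any meaningless situation it also stops.

Start this machine in an arbitrary configuration with input $w$. It either stops or eventually completes a restoration. It is then in a configuration $c_w$ that depends only on $w$. From $c_w$ it makes $|\Gamma|^N-1$ round trips without an overflow, during which $\TT$ halts. So it returns to $c_w$ if $w\in\LL$, and it stops otherwise. Join each configuration to its successor by an edge. The components of the resulting graph that contain no stopping configuration correspond bijectively to the words of length $N$ in $\LL$.

A \emph{letter} consists of the contents of a cell and a marker, which is $\lft$, $\rgt$ or a state of the finite control. Let $V$ be free on the letters. Configurations are the words whose markers read $\lft\cdots\lft\,z\,\rgt\cdots\rgt$, where $z$ is a state. Let $R_k$ be generated by the following elements, in positions $k$ and $k+1$.
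\begin{enumerate}
\item The monomials whose markers are not of the form $\lft\lft$, $\lft z$, $z\rgt$ or $\rgt\rgt$. If $k=1$ we add those that start with $\rgt$, and if $k=N-1$ those that end with $\lft$.
\item The differences $x\otimes y-x'\otimes y'$, where a move of the head between the cells $k$ and $k+1$ turns $xy$ into $x'y'$.
\item The monomials that contain a head which is about to stop.
\end{enumerate}
The group $R_k$ depends only on whether $k$ is the first index, the last, or neither. The relations (1) kill exactly the words that are not configurations. In any context, the two sides of a relation (2) are either both configurations or both not. So the quotient is free on the components without a stopping configuration. The last assertion holds because the input is constant on each component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $g\ge2$ with $f(n)\le g^{n+5}$ for all $n$. Let $\LL$ consist of the words of length $n+5$ that represent a number less than $f(n)$ in base $g$, for all $n\ge0$. It can be decided in linear space. Apply Lemma~\ref{machine}, and then Corollary~\ref{algebras} with $\mathbf R'=(R')$ and $\mathbf R''=(R'')$. The corner of $K_n$ is a quotient of $V^{\otimes(n+5)}$, and it is free of rank $f(n)$.
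\end{proof}

Since $\beta$ does not depend on the sequence $\mathbf R'$, we can hand the input of a computation to $\alpha$ alone.

\begin{theorem}\label{undecidable}
There is a positive braid $\beta$ for which the following problem is undecidable. Given a positive braid $\alpha$ on the same strands such that every $K_n$ is a knot, determine whether the leading coefficient of $P_{K_n}$ is $1$ for all $n$.
\end{theorem}

\begin{proof}
Let $\LL$ consist of all words $*\cdots*$ and all words $x\#\cdots\#$, where $x$ is a binary string on which a fixed universal machine halts within as many steps as the whole word has symbols. Take $R'$, $R$ and $R''$ from Lemma~\ref{machine}. Let $\RR$ consist of these subgroups and of their enlargements by monomials that restrict the input symbols in the two positions. This is a finite set. Apply Corollary~\ref{algebras} to the enlargement of $R$ that allows only $\#$ and $*$ in its left position. This fixes $\beta$.

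Given a non-empty string $x$, choose $\mathbf R'$ of the same length so that it allows only $x_k$ and $*$ in position $k$. Choose $\mathbf R''$ so that it allows only $\#$ and $*$ in the last two positions. We can compute the corresponding braid $\alpha$. The corner of $K_n$ has one generator for the word $*\cdots*$, and a second one exactly if the universal machine halts on $x$ within $|x|+n+4$ steps. So all leading coefficients are $1$ if and only if it never halts on $x$.
\end{proof}

We end with an example in which the relations have coefficients other than $\pm1$.

\begin{theorem}\label{torsion}
There are positive braids $\alpha$ and $\beta$ such that every $K_n$ is a knot with corner
\[
\bigoplus_{0\le k<2^{n+4}}\Z/k\Z .
\]
\end{theorem}

\begin{proof}
Use the letters $(\epsilon,z)$, where $\epsilon\in\{0,1\}$ and $z$ is $\lft$, $\rgt$, or one of two states $u$ and $v$. Impose the relations (1) from the proof of Lemma~\ref{machine}, together with
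\begin{align*}
(\epsilon,u)\otimes(\epsilon',\rgt)&=(\epsilon,\lft)\otimes(\epsilon',u),\\
(\epsilon,v)\otimes(\epsilon',\rgt)&=2\,(\epsilon,\lft)\otimes(\epsilon',v)+\epsilon\,(\epsilon,\lft)\otimes(\epsilon',u).
\end{align*}
Also kill the state $v$ in the first and last positions, and the digit $1$ in the last position.

The quotient of $V^{\otimes N}$ is a direct sum over the digit strings $\epsilon_1\cdots\epsilon_{N-1}0$. Each summand has generators $u_l$ and $v_l$, indexed by the position $l$ of the head, and relations
\[
u_l=u_{l+1},\qquad v_l=2v_{l+1}+\epsilon_lu_{l+1},\qquad v_1=v_N=0 .
\]
It is therefore $\Z/k\Z$ with $k=\sum_l2^{l-1}\epsilon_l$. Now apply Corollary~\ref{algebras} with $N=n+5$.
\end{proof}

These knots have a fixed number of strands and $O(n)$ crossings, and their Khovanov homology has torsion at exponentially many different primes. Hence no algorithm can list its cyclic summands in polynomial time, even if multiplicities are written in binary.

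\end{document}
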